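\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\newtheoremstyle{stmt}{1em}{1em}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\theoremstyle{stmt}
\newtheorem{IntroTheorem}{Theorem}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newcommand{\parref}[1]{\textbf{\ref{#1}}}
\newcommand{\para}[1]{\subsection{#1}\textbf{---}\;}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Fb}{\overline{\mathbf{F}}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cXb}{\overline{\mathcal{X}}}
\newcommand{\cA}{\mathcal{A}}
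\newcommand{\sO}{\mathcal{O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\CH}{CH}

\title[Intersections of two quadrics over function fields]{Rational points on
intersections of two quadrics over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the rational points of a smooth complete intersection of two
quadrics of dimension at least $2$ over a global function field are dense in its
Brauer--Manin set, with no restriction on the characteristic. In particular, the
Hasse principle and weak approximation hold in dimension at least $3$. The
existence of rational points was proved by Tian in odd characteristic;
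characteristic $2$ is the case in which the obstruction is $p$-primary. Our main
tool is an interpolation result which joins two sections of a family of conic
bundles while holding them still at the bad places. We apply it to a section and
its Frobenius conjugate, and identify the vertical curves that break off with the
Brauer--Manin obstruction.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A smooth quadric over a global field has a rational point as soon as it has one
over every completion. For a smooth complete intersection $X \subset \PP^n$ of two
quadrics, this already fails when $n = 4$, that is, for quartic del Pezzo
surfaces. A conjecture going back to Colliot-Th\'el\`ene and Sansuc \cite{CTS}
predicts that the Brauer group accounts for all such failures: the set $X(k)$
should be dense in
\[
X(\Ad_k)^{\Br} \coloneqq
\Big\{(x_v) \in \prod\nolimits_v X(k_v) :
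\sum\nolimits_v \inv_v \beta(x_v) = 0 \;\text{for all}\; \beta \in \Br(X)\Big\}.
\]
Our aim is to prove this for every $n \geq 4$ when $k$ is the function field of a
curve over a finite field.

Over number fields, the problem has a long history. The Hasse principle was
established by Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer in \cite{CTSSD}
for $n \geq 8$, and by Heath-Brown in \cite{HB} for $n = 7$. Wittenberg reaches
$n \geq 5$ in \cite{Wit}, assuming Schinzel's hypothesis and the finiteness of
Tate--Shafarevich groups. For $n = 4$, Salberger and Skorobogatov show in
\cite{SS} that the density statement holds once one rational point is known.

Over function fields, rational points are sections of a fibration over a curve,
and so can be studied geometrically. In this way, Tian proves in \cite{Tian1} the
Hasse principle and weak approximation for $n \geq 5$ in odd characteristic. He
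shows in \cite{Tian2}, again in odd characteristic, that the Brauer--Manin
obstruction is the only one to the existence of a point on a quartic del Pezzo
surface; see also \cite{TZ} for cases of weak approximation on these surfaces. The
restriction on the characteristic $p$ is a serious one. A rational point exists if
and only if there is a zero-cycle of odd degree, so the question is $2$-primary,
whereas the cycle-theoretic methods of \cite{Tian2} work at primes different from
$p$. Our main result removes the restriction and gives the full density statement.

\begin{IntroTheorem}\label{intro-surfaces}
Let $X$ be a quartic del Pezzo surface over a global function field $k$ of any
characteristic. Then $X(k)$ is dense in $X(\Ad_k)^{\Br}$.
\end{IntroTheorem}

This is \parref{approx-main}. Taking hyperplane sections then gives, in
\parref{higher-main}:

\begin{IntroTheorem}\label{intro-higher}
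Let $X \subset \PP^n$, with $n \geq 5$, be a smooth complete intersection of two
quadrics over a global function field $k$ of any characteristic. Then $X$
satisfies the Hasse principle and weak approximation.
\end{IntroTheorem}

Our approach begins over the algebraic closure $\Fb$ of the constant field. There,
a quartic del Pezzo surface acquires a point, and with it a conic bundle structure
on a blowup. This structure depends on the point and does not descend to $k$. It
does, however, suffice to compare a point with its Frobenius conjugate, and this
leads to the following statement about zero-cycles, which includes the $p$-primary
part.

\begin{IntroTheorem}\label{intro-cycles}
Let $X$ be a smooth projective geometrically rational surface over $k = \FF(B)$.
Assume that:
\begin{enumerate}
\item $X$ is birational over $\Fb(B)$ to a conic bundle over $\PP^1$; and
\item $X(\Ad_k)^{\Br} \neq \varnothing$.
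\end{enumerate}
Then $X$ has a zero-cycle of degree $1$.
\end{IntroTheorem}

This is \parref{cycles-main}. To prove it, choose a model $\cX \to B$ of $X$ and a
section $s$ over $\Fb$ which approximates a given adelic point at the bad places.
Its Frobenius conjugate $\sigma s$ does so too. We construct in
\parref{families-interpolation} a family of sections through $s$ and $\sigma s$
which remains close to the adelic point. Curves can then break off only in good
fibres, so $\sigma s - s$ is algebraically equivalent to a cycle in those fibres.
Counting degrees of Azumaya algebras on curves shows in
\parref{cycles-comparison} that this cycle computes the Brauer--Manin obstruction.
When the obstruction vanishes, the class of $s$ may be corrected to a Galois
invariant one, and this descends by a theorem of Koll\'ar and Tian \cite{KT}.

Relating the Brauer--Manin obstruction to one-cycles on a model is an idea of
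Saito \cite{Saito} and Colliot-Th\'el\`ene \cite{CT}, and the use of \cite{KT} for
the descent follows \cite{Tian2}. The interpolation and the degree count replace
the cohomological part of these arguments. The passage from existence to density
follows the strategy of \cite{SS}, combining Salberger's method \cite{Sal} with a
residuation argument in the manner of Colliot-Th\'el\`ene and Coray \cite{CTC}; we
give proofs valid in all characteristics. Nothing new is claimed over number
fields.

\medskip\noindent\textbf{Outline. --- }%
The geometry of quartic del Pezzo surfaces is recalled in
\S\parref{section-geometry}. Families of sections are constructed in
\S\parref{section-families} and compared with Brauer classes in
\S\parref{section-cycles}, where Theorem \parref{intro-cycles} is proved. Theorem
\parref{intro-surfaces} is proved in \S\parref{section-approx} and Theorem
\parref{intro-higher} in \S\parref{section-higher}.

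\medskip\noindent\textbf{Conventions. --- }%
Throughout, $B$ is a smooth projective geometrically connected curve over a finite
field $\FF$, and $k \coloneqq \FF(B)$. A bar over an $\FF$-scheme denotes base
change to $\Fb$, the Frobenius of $\Fb/\FF$ is $\sigma$, and
$K \coloneqq \Fb(B)$. The completion of $K$ at a closed point $b \in \Bb$ is $K_b$;
it contains $k_v$ for the place $v$ below $b$. A separable closure of a field $E$
is written $E^s$. A \emph{conic bundle} is a smooth projective surface with a
morphism to $\PP^1$ whose generic fibre is a smooth conic.

\section{Quartic del Pezzo surfaces and conic bundles}\label{section-geometry}
This section collects the geometric input, over an arbitrary infinite field $E$.
The two statements used later are \parref{geometry-cubic}, which produces a conic
bundle from a rational point, and \parref{geometry-sym}, which converts
zero-cycles of degree $9$ into points.

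\para{Lines}\label{geometry-lines}
The Picard scheme of a smooth projective geometrically rational surface $X$ is
\'etale, so $\Pic(X_{E^s})$ is the full geometric Picard group. It is unimodular
for the intersection form. In particular, the lines on a del Pezzo surface are
defined over $E^s$, each being the only member of its linear system. A quartic del
Pezzo surface has $16$ lines, of which at most two pass through any point.

If $Y$ is a smooth cubic surface containing a line over $E$, projection from the
line gives a conic bundle $\pi \colon Y \to \PP^1$. It has five singular geometric
fibres, each consisting of two distinct lines defined over $E^s$. It has a section
over the field of definition of the $27$ lines.

\begin{Lemma}\label{geometry-cubic}
Let $X$ be a quartic del Pezzo surface with $X(E) \neq \varnothing$. Then the
blowup of $X$ at a suitable $E$-point is a smooth cubic surface containing a line
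over $E$.
\end{Lemma}

\begin{proof}
It suffices to find an $E$-point lying on none of the lines. Let $o \in X(E)$. If
$o$ lies on exactly one line, then that line is defined over $E$, and projection
from it is birational onto $\PP^2$; so $X(E)$ is Zariski dense. If $o$ lies on two
lines $\ell$ and $\ell'$, then $|{-K_X} - \ell - \ell'|$ is a base point free
pencil of conics over $E$ of which $\ell$ and $\ell'$ are sections. Its member
through $o$ is smooth, since there is no third line through $o$. This conic has an
$E$-point, and hence infinitely many.
\end{proof}

\begin{Proposition}\label{geometry-sym}
Let $Y$ be a smooth cubic surface containing a line over $E$. There exist a class
$c \in \CH_0(Y)$ and a rational map $\rho \colon \Sym^9 Y \dashrightarrow Y$ such
that:
\begin{enumerate}
\item $\rho$ is birational to the projection $Y \times \PP^{16} \to Y$; and
\item $[z] = [\rho(z)] + c$ in $\CH_0(Y_{E'})$ for every extension $E'/E$ and every
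$E'$-point $z$ of a fixed dense open subset of $\Sym^9 Y$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $f$ be the class of a fibre of $\pi$, and set
$L_g \coloneqq -K_Y + (g-1)f$ for $g \geq 1$. This is very ample with
$L_g \cdot f = 2$, and its smooth members have genus $g$. Restricting to a fibre
shows inductively that $h^1(L_g) = 0$ and $h^0(L_g) = 3g+1$. Let $I_d$ be the
variety of pairs $(C,z)$, where $C \in |L_g|$ is smooth and $z$ is an effective
divisor of degree $d$ on $C$. It is geometrically integral of dimension $3g+d$.

For $d \leq 3g$, a general divisor $z$ on $C$ imposes $d$ independent conditions on
$|L_g|$. The pairs with this property therefore form an open subset of a
projectivized vector bundle of fibre dimension $3g-d$ over an open subset of
$\Sym^d Y$. Thus $I_{3g}$ is birational to $\Sym^{3g} Y$, and $I_g$ is birational
to $\Sym^g Y \times \PP^{2g}$.

For general $(C,z) \in I_{3g}$, the degree $g$ line bundle $\sO_C(z - gf)$ has a
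unique effective divisor $z'$. The resulting map $I_{3g} \dashrightarrow I_g$ is
birationally the projectivization of the vector bundle with fibres
$\mathrm{H}^0(C, \sO_C(z' + gf))$, which has rank $2g+1$. We obtain a map
$\Sym^{3g} Y \dashrightarrow \Sym^g Y$ which is birationally the projection from a
product with $\PP^{4g}$, and under which $[z] = [z'] + g\,(f \cdot L_g)$. Compose
the maps for $g = 3$ and $g = 1$.
\end{proof}

\section{Families of sections}\label{section-families}
In this section, we work over $K = \Fb(B)$ and regard $K$-points as sections over
$\Bb$. The main result is \parref{families-interpolation}: two points of a conic
bundle which are close at finitely many places lie in a family which stays close
to them at those places.

\para{Balls}\label{families-balls}
Let $V$ be a smooth surface over $K_b = \Fb(\!(\varpi)\!)$ and let $x \in V(K_b)$.
Embed an affine neighbourhood of $x$ as a closed subscheme of affine space, with
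coordinates $u_1,\ldots,u_N$ vanishing at $x$, so that $u_1, u_2$ are local
parameters at $x$ and $u_3,\ldots,u_N$ vanish there to order at least $2$. Given an
integer $e$ and an $\Fb$-algebra $A$, let $\DD(A)$ be the set of
$A(\!(\varpi)\!)$-points of this neighbourhood with all coordinates in
$\varpi^e A[\![\varpi]\!]$. This set is open for the $\varpi$-adic topology. For
$e$ large, Hensel's lemma shows that
\[
(u_1,u_2) \colon \DD(A) \to \big(\varpi^e A[\![\varpi]\!]\big)^2
\]
is bijective for every $A$, the inverse being given by convergent power series
over $K_b$. We then call $\DD$ a \emph{ball} centred at $x$. To \emph{shrink} the
ball is to increase $e$. By the implicit function theorem, each of the following
holds for all $A$ after shrinking:
\begin{enumerate}
\item\label{balls-function}
a given function $g$, regular at $x$, maps $\DD(A)$ into
$g(x) + \varpi^M A[\![\varpi]\!]$, for a given $M$; and
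\item\label{balls-etale}
the points of $\DD(A)$ lift, functorially in $A$, to a given \'etale neighbourhood
$(V',x') \to (V,x)$ with $x' \in V'(K_b)$, by means of its local analytic section.
\end{enumerate}

\para{Parameter curves}\label{families-rings}
Let $\Sigma \subset \Bb$ be a nonempty finite set of closed points, and let
$\varpi \in K$ be a uniformizer at each of them. Given a smooth projective
connected curve $T$ over $\Fb$ with two distinct closed points $\tau_0$ and
$\tau_1$, write $A$ for the semilocal ring of $T$ at these points, $h$ for a
generator of its Jacobson radical, and $R_0$ for the semilocal ring of
$T \times \Bb$ at $\{\tau_0,\tau_1\} \times \Sigma$. The $\varpi$-adic completion of
$R_0$ is $\prod_{b \in \Sigma} A[\![\varpi]\!]$, so there is a dense inclusion of
$K$-algebras
\[
R \coloneqq R_0[1/\varpi] \subset
\widehat{R} \coloneqq \prod\nolimits_{b \in \Sigma} A(\!(\varpi)\!).
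\]
Regular semilocal domains are factorial, so $R$ and the factors of $\widehat{R}$
are principal ideal domains. Restriction to the curves $\tau_i \times \Bb$
identifies $R/hR$ with $K \times K$, and $\widehat{R}/h\widehat{R}$ with
$\prod_b (K_b \times K_b)$.

\begin{Proposition}\label{families-interpolation}
Let $\pi \colon Y \to \PP^1$ be a conic bundle over $K$, and for $b \in \Sigma$ let
$y_b \in Y(K_b)$ lie on a smooth fibre over $\mathbf{A}^1$. There are balls $\DD_b$
centred at $y_b$ with the following properties, which persist upon shrinking:
\begin{enumerate}
\item\label{interpolation-dense}
the $K$-points of $Y$ are dense in $\prod_{b \in \Sigma} \DD_b(\Fb)$; and
\item\label{interpolation-family}
if $s_0, s_1 \in Y(K)$ lie in every $\DD_b(\Fb)$, then there exist
$(T,\tau_0,\tau_1)$ as in \parref{families-rings} and $\tilde{s} \in Y(R)$ which
lies in every $\DD_b(A)$ and reduces to $(s_0,s_1)$ modulo $h$.
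\end{enumerate}
\end{Proposition}

\begin{proof}
Let $t$ be the coordinate on $\mathbf{A}^1$ and let $\delta \in K[t]$ cut out the
locus of singular fibres. Define the balls using $u_1 = t - t(y_b)$, and shrink
them so that $\delta$ maps $\DD_b(A)$ into
$\delta(y_b)(1 + \varpi A[\![\varpi]\!])$. For \ref{interpolation-dense},
approximate the $t$-coordinates by an element of $K$. The fibre there is a smooth
conic with $K_b$-points near the given ones. It is $\PP^1_K$ by Tsen's theorem, and
so satisfies weak approximation.

For \ref{interpolation-family}, let $\lambda$ be a variable and put
$t_\lambda \coloneqq (1-\lambda)\,t(s_0) + \lambda\, t(s_1)$. Tsen's theorem over an
algebraic closure of $\Fb(\lambda)$ provides a finite cover
$\lambda \colon T \to \PP^1$ such that the fibre of $\pi$ at $t_\lambda$ has a point
over the function field of $T \times \Bb$. Choose $\tau_i \in T$ with
$\lambda(\tau_i) = i$, and let $C$ be the pullback of $\pi$ along
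$t_\lambda \in \mathbf{A}^1(R)$. By the choice of the balls, $\delta(t_\lambda)$ is
the product of an element of $K^\times$ and a unit of $R_0$. So $C$ is a smooth
conic over $R$. Its rational point extends to an $R$-point, and since $R$ is
principal, we may identify $C$ with $\PP^1_R$.

Let $\hat{s} \in \prod_b \DD_b(A)$ be the point with coordinates
$(1-\lambda)\,u_j(s_0) + \lambda\, u_j(s_1)$ for $j = 1,2$. It lies in
$C(\widehat{R}) = \PP^1(\widehat{R})$ and reduces to $(s_0,s_1)$ modulo $h$.
Represent $\hat{s}$ by a unimodular vector $\hat{a} \in \widehat{R}^2$, and $s_i$ by
a vector $a_i \in K^2$. Then
\[
\hat{a} \equiv \gamma \cdot (a_0,a_1) \pmod{h}
\quad\text{for some}\;
\gamma \in \prod\nolimits_b (K_b^\times \times K_b^\times).
\]
Rescaling $a_0$ and $a_1$ by elements of $K^\times$, we may assume that all
components of $\gamma$ have valuation zero. Then $\gamma$ lifts to a unit of
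$\prod_b A[\![\varpi]\!]$, so after rescaling $\hat{a}$ we may take $\gamma = 1$.
Lift $(a_0,a_1)$ to $a \in R^2$ and write $\hat{a} = a + h\hat{w}$. If $w \in R^2$
is close enough to $\hat{w}$, then $a + hw$ is unimodular over $\widehat{R}$ and
defines a point $\tilde{s} \in C(R)$ lying in every $\DD_b(A)$. Its reduction modulo
$h$ is $(s_0,s_1)$.
\end{proof}

The conclusion of
\parref{families-interpolation}\ref{interpolation-family} is preserved upon
replacing $T$ by a finite cover and the $\tau_i$ by points above them.

\section{Brauer classes and vertical cycles}\label{section-cycles}
The goal of this section is the following statement. We first set up a model of
the surface and an invariant of its vertical cycles, then compute this invariant
in \parref{cycles-comparison} for the families of \S\parref{section-families}.

\begin{Theorem}\label{cycles-main}
Let $X$ be a smooth projective geometrically rational surface over $k$ such that
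$X_K$ is birational to a conic bundle. If $X(\Ad_k)^{\Br} \neq \varnothing$, then
$X$ has a zero-cycle of degree $1$.
\end{Theorem}

\para{Models}\label{cycles-models}
By resolution of singularities of threefolds over perfect fields \cite{CP}, the
surface $X$ is the generic fibre of a flat morphism $\cX \to B$ from a smooth
projective threefold over $\FF$. Write $\mathrm{A}_1$ for the group of one-cycles
modulo algebraic equivalence. We use the following result of Koll\'ar and Tian
\cite{KT}, in the form in which it is applied in \cite{Tian2}:

\smallskip
\emph{Let $V$ be a smooth projective geometrically connected variety over a finite
field which is separably rationally connected in codimension $1$. Then
$\mathrm{A}_1(V) \to \mathrm{A}_1(\overline{V})^{\sigma}$ is an isomorphism.}
\smallskip

The hypothesis means that the tangent bundle of $\overline{V}$ restricts on some
rational curve to a sum of line bundles of nonnegative degree, at most one of
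which is trivial. It holds for $\cX$: take a very free curve in a general fibre.

\para{Slopes}\label{cycles-slopes}
Let $P \coloneqq \Pic(X_{k^s})$. Suppose that $\cA$ is an Azumaya algebra of degree
$m$ on $X$ which becomes isomorphic to $\End(\mathcal{E})$ over $k^s$. The bundle
$\mathcal{E}$ is unique up to twist by a line bundle, so its \emph{slope}
\[
\mu(\cA) \coloneqq c_1(\mathcal{E})/m \in P \otimes \QQ/\ZZ
\]
is well defined and Galois invariant. If $g^*\mathcal{E} \cong \mathcal{E} \otimes L_g$
for $g \in \Gal(k^s/k)$, then $g^*c_1(\mathcal{E}) - c_1(\mathcal{E}) = mL_g$. So the
connecting homomorphism of $0 \to P \to P \otimes \QQ \to P \otimes \QQ/\ZZ \to 0$
takes $\mu(\cA)$, up to sign, to the image of $\cA$ under the Hochschild--Serre map
\[
\ker\big(\Br(X) \to \Br(X_{k^s})\big) \to \mathrm{H}^1(k,P).
\]
This map is surjective because $\mathrm{H}^3(k,\mathbf{G}_m) = 0$, its target is
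finite, and every Brauer class on $X$ is represented by an Azumaya algebra. Fix a
finite set $\mathfrak{A}$ of such algebras which maps onto $\mathrm{H}^1(k,P)$.

Choose a finite Galois extension $k'/k$, with group $G$, over which a basis of $P$
and the isomorphisms $\cA \cong \End(\mathcal{E})$ for $\cA \in \mathfrak{A}$ are
defined. Choose a nonempty open $U \subsetneq B$ over which $\cX$ is smooth with
geometrically rational fibres, the normalization $U'$ of $U$ in $k'$ is \'etale,
each $\cA \in \mathfrak{A}$ extends to an Azumaya algebra on $\cX_U$, and the
bundles and isomorphisms just mentioned extend to $\cX_{U'}$.

\para{Vertical cycles}\label{cycles-vertical}
A closed point $b'$ of $\overline{U'}$ above $b \in \Ub$ gives a restriction map
$P \to \Pic(\cXb_b)$. It is an isomorphism, being an isometry between unimodular
lattices of the same rank, and changing $b'$ alters it by an element of $G$. Call a
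one-cycle on $\cXb$ \emph{vertical} if it is supported in fibres over $\Ub$.
Summing over the fibres assigns to each vertical cycle $z$ a class
\[
\cl(z) \in P_G
\]
in the coinvariants of $P$. The intersection form identifies $\Hom(P_G,\QQ/\ZZ)$
with $(P \otimes \QQ/\ZZ)^G$. By \parref{cycles-slopes}, the latter is generated by
$P^G \otimes \QQ/\ZZ$ together with the slopes $\mu(\cA)$ for
$\cA \in \mathfrak{A}$.

\begin{Lemma}\label{cycles-coboundary}
If $z$ is vertical and $\cl(z) = 0$, then $z$ is algebraically equivalent to
$\sigma w - w$ for some vertical cycle $w$.
\end{Lemma}

\begin{proof}
Let $N \subseteq \mathrm{A}_1(\cXb)$ be the group of classes of vertical cycles. For
$D \in P$, write $[D,b'] \in N$ for the class of its restriction at $b'$. This
depends only on the connected component of $\overline{U'}$ containing $b'$. These
components are permuted transitively by $\sigma$, and
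$\sigma[D,b'] = [D,\sigma b']$. Thus the image of $[D,b']$ in $N/(\sigma-1)N$ does
not depend on $b'$. Since acting on $D$ by $G$ amounts to moving $b'$, we get a
homomorphism $P_G \to N/(\sigma-1)N$, and it sends $\cl(z)$ to the class of $z$.
\end{proof}

\para{Degrees of orders}\label{cycles-degrees}
Let $S \coloneqq B \setminus U$, and let $\Sigma \subset \Bb$ be its preimage. Fix
points $x_v \in X(k_v)$ for $v \in S$, and for each $b \in \Sigma$ above $v$ a ball
$\DD_b$ centred at $x_v$. Let $\cA \in \mathfrak{A}$ have degree $m$. The scheme of
isomorphisms between $\cA$ and the constant algebra $\cA(x_v)$ is smooth over
$X_{k_v}$ and has a $k_v$-point above $x_v$. It therefore has a section on an
\'etale neighbourhood of $x_v$. After shrinking the balls,
\parref{families-balls}\ref{balls-etale} provides isomorphisms
\begin{equation}\label{trivialization}
s^*\cA \cong \cA(x_v) \otimes_{k_v} A(\!(\varpi)\!)
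\quad\text{for}\; s \in \DD_b(A), \tag{$\star$}
\end{equation}
functorial in $A$. They come from an analytic section defined over $k_v$, so they
are compatible with $\sigma$.

Choose a maximal order $\Lambda_b$ in the matrix algebra
$\cA(x_v) \otimes_{k_v} K_b$ for each $b \in \Sigma$. A point $s \in X(K)$ lying in
all the balls extends to a section of $\cXb \to \Bb$. By \eqref{trivialization}, the
collection $\Lambda = (\Lambda_b)$ extends $s^*\cA$ from $\Ub$ to an Azumaya algebra
on $\Bb$. By Tsen's theorem, this is $\End(\mathcal{V})$ for a bundle $\mathcal{V}$
of rank $m$, unique up to twist. Set
\[
d(s,\Lambda) \coloneqq \deg(\mathcal{V})/m \in \QQ/\ZZ.
\]
The next two statements compute $d(\sigma s,\Lambda) - d(s,\Lambda)$, first
arithmetically and then geometrically.

\begin{Lemma}\label{cycles-frobenius}
Suppose that both $s$ and $\sigma s$ lie in all the balls. Then, with a sign
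depending only on conventions,
\[
d(\sigma s,\Lambda) - d(s,\Lambda) = \pm\sum\nolimits_{v \in S} \inv_v \cA(x_v).
\]
\end{Lemma}

\begin{proof}
Replacing $\Lambda_b$ by $g\Lambda_b g^{-1}$ modifies $\mathcal{V}$ at $b$, and
changes $d(s,\Lambda)$ by $-\operatorname{ord}_b(\det g)/m$. This does not depend on
$s$, so the left side does not depend on $\Lambda$. For $v \in S$ of degree $e$,
choose $b$ above $v$ and arrange that $\Lambda_{\sigma^i b} = \sigma^i\Lambda_b$ for
$0 \leq i < e$. Transport of structure gives
$d(s,\Lambda) = d(\sigma s,\sigma\Lambda)$. Above $v$, the collections $\Lambda$ and
$\sigma\Lambda$ differ only at $b$, where they are $\Lambda_b$ and
$\sigma^e\Lambda_b$.

Now $K_b$ is the completed maximal unramified extension of $k_v$, and $\sigma^e$ is
its Frobenius. Identify $\Lambda_b$ with the ring of integral matrices. Then
$\sigma^e$ acts on $\cA(x_v) \otimes_{k_v} K_b$ as the entrywise Frobenius followed
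by conjugation by a matrix $g$, so that $\sigma^e\Lambda_b = g\Lambda_b g^{-1}$.
Finally, $\operatorname{ord}_b(\det g)/m$ is, up to sign, the usual expression for
the invariant of $\cA(x_v)$ in terms of an unramified splitting.
\end{proof}

Shrink the balls once more, using \parref{families-balls}\ref{balls-function}, so
that the coordinate functions of an affine neighbourhood in $\cXb$ of the reduction
of $x_v$ at $b$ map $\DD_b(A)$ into $A[\![\varpi]\!]$.

\begin{Proposition}\label{cycles-comparison}
Let $\tilde{s} \in X(R)$ lie in every $\DD_b(A)$ and reduce to $(s_0,s_1)$ modulo
$h$. Then $s_1 - s_0$ is algebraically equivalent on $\cXb$ to a vertical cycle $z$
such that, for every $\cA \in \mathfrak{A}$,
\[
\mu(\cA) \cdot \cl(z) = d(s_1,\Lambda) - d(s_0,\Lambda).
\]
\end{Proposition}

\begin{proof}
By Tsen's theorem, we may replace $T$ by a finite cover so that each
$\tilde{s}^*\cA$ splits over the function field of $T \times \Bb$. View $\tilde{s}$
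as a rational map $T \times \Bb \dashrightarrow \cXb$ over $\Bb$. It is a morphism
near each point $(\tau_i,b)$ with $b \in \Sigma$: the coordinate functions above
pull back to rational functions lying in $A[\![\varpi]\!]$, and these are regular at
$(\tau_i,b)$ by faithful flatness of completion. Resolve the map by blowing up
points of indeterminacy to obtain a morphism $W \to \cXb$ from a smooth projective
surface.

The fibre of $W \to T$ over $\tau_i$ is the sum of a copy $\Bb_i$ of $\Bb$ and an
exceptional divisor lying over $\Ub$. Its pushforward is $s_i + z_i$, with $z_i$
vertical. The two fibres are algebraically equivalent, so $s_1 - s_0$ is equivalent
to $z \coloneqq z_0 - z_1$.

Fix $\cA \in \mathfrak{A}$ of degree $m$. Its pullback to the smooth surface
$W \times_{\Bb} \Ub$ is generically split, so it is $\End(\mathcal{V})$ for a vector
bundle $\mathcal{V}$. At the generic point of $T \times b$, for $b \in \Sigma$, the
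order $\Lambda_b$ and \eqref{trivialization} determine a maximal order; extend
$\mathcal{V}$ there by a lattice having this as its endomorphism ring. Extend
$\mathcal{V}$ arbitrarily along the exceptional curves over $\Sigma$, none of which
lies over $\tau_0$ or $\tau_1$, and take the reflexive hull. The result is a vector
bundle $\mathcal{V}$ on $W$.

Over $A[\![\varpi]\!]$, the reflexive orders $\End(\mathcal{V})$ and
$\Lambda_b \otimes A[\![\varpi]\!]$ agree after inverting $\varpi$ and at the generic
point of $\varpi = 0$, so they are equal. Hence $\mathcal{V}|_{\Bb_i}$ computes
$d(s_i,\Lambda)$. On an exceptional curve over $\Ub$, the bundle $\mathcal{V}$ is a
twist of the pullback of the bundle $\mathcal{E}$ from \parref{cycles-slopes}.
Therefore the degree of $\mathcal{V}$ on the fibre over $\tau_i$, divided by $m$, is
\[
d(s_i,\Lambda) + \mu(\cA) \cdot \cl(z_i) \in \QQ/\ZZ.
\]
This degree is the same for the two fibres, which gives the formula.
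\end{proof}

\begin{proof}[Proof of \parref{cycles-main}]
Let $(x_v) \in X(\Ad_k)^{\Br}$. For $\cA \in \mathfrak{A}$ and $v \notin S$, the
algebra $\cA(x_v)$ extends over the valuation ring of $k_v$ and so is split. Thus
$\sum_{v \in S} \inv_v \cA(x_v) = 0$. Let $Y \to \PP^1$ be a conic bundle birational
to $X_K$. By \eqref{trivialization}, the invariants are locally constant in $x_v$.
So we may move the $x_v$ for $v \in S$ until, at each $b \in \Sigma$, they lie in an
open subset common to $X_K$ and $Y$ and on smooth fibres over $\mathbf{A}^1$.

Take balls as in \parref{families-interpolation} inside this open subset, and
shrink them as above. The adelic point is fixed by $\sigma$, which acts continuously
on $\prod_{b \in \Sigma} X(K_b)$. So
\parref{families-interpolation}\ref{interpolation-dense} provides $s \in X(K)$ such
that $s$ and $\sigma s$ lie in all the balls. Join them by
\parref{families-interpolation}\ref{interpolation-family}. The generic point of the
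resulting family lies in the common open subset, so it extends to a point of $X(R)$
by properness, and this too joins $s$ and $\sigma s$ within the balls. By
\parref{cycles-frobenius} and \parref{cycles-comparison}, we have
$\sigma s - s = z$ in $\mathrm{A}_1(\cXb)$, where $z$ is vertical and
\[
\mu(\cA) \cdot \cl(z) = 0 \quad\text{for all}\; \cA \in \mathfrak{A}.
\]
Next, every $D \in P^G$ has a positive multiple which comes from a divisor on $\cX$.
This divisor is fixed by $\sigma$, so it has the same degree on $s$ and $\sigma s$,
whence $D \cdot \cl(z) = 0$. It follows from \parref{cycles-vertical} that
$\cl(z) = 0$.

By \parref{cycles-coboundary}, there is a vertical cycle $w$ such that
$s - w \in \mathrm{A}_1(\cXb)$ is fixed by $\sigma$. By \parref{cycles-models}, this
is the class of a one-cycle on $\cX$. That cycle has degree $1$ over $B$, so it
restricts to a zero-cycle of degree $1$ on $X$.
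\end{proof}

\section{Approximation on quartic del Pezzo surfaces}\label{section-approx}
We now pass from zero-cycles to rational points. Existence follows quickly from
\parref{cycles-main}. For density, we approximate zero-cycles of degree $9$ on the
associated conic bundle and return to points via \parref{geometry-sym}.

\begin{Proposition}\label{approx-existence}
A quartic del Pezzo surface $X$ over $k$ with $X(\Ad_k)^{\Br} \neq \varnothing$ has
a rational point.
\end{Proposition}

\begin{proof}
Let $X$ be defined by quadratic forms $q_0$ and $q_1$ in five variables. By the
Tsen--Lang theorem, $X(K) \neq \varnothing$, so $X_K$ is birational to a conic
bundle by \parref{geometry-cubic}. Thus \parref{cycles-main} gives a closed point of
odd degree on $X$, and $q_0 + tq_1$ is isotropic over an odd degree extension of
$k(t)$. Springer's theorem makes it isotropic over $k(t)$. By the Amer--Brumer
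theorem, this implies that $q_0$ and $q_1$ have a common nontrivial zero over $k$.
Both theorems hold in every characteristic: see \cite[Corollary 18.5 and Theorem
17.14]{EKM}.
\end{proof}

\para{Vertical Brauer classes}\label{approx-classes}
Let $\pi \colon Y \to \PP^1$ be the conic bundle on a smooth cubic surface with a
line over $k$. Choose the coordinate $t$ so that the fibre at infinity is smooth.
By \parref{geometry-lines}, the singular fibres lie over the roots of a monic
separable quintic $\Delta \in k[t]$. Write $k[t]/(\Delta) = \prod_{i=1}^r k_i$ as a
product of fields, let $e_i \in k_i$ be the image of $t$, and let
$\chi_i \in \mathrm{H}^1(k_i,\ZZ/2)$ describe the Galois action on the two lines in
the fibre over $e_i$. For $\epsilon \in (\ZZ/2)^r$ with
$\sum_i \epsilon_i \Cor_{k_i/k}\chi_i = 0$, set
\[
\beta_\epsilon \coloneqq
\sum\nolimits_i \epsilon_i \Cor_{k_i/k}(\chi_i, e_i - t) \in \Br(k(Y)).
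\]
These classes are split by a separable extension of constants, so their residues
are defined, and given by the usual formula, in any characteristic. The residues
along the singular fibres vanish because $\chi_i$ becomes trivial in the function
field of each component of the fibre over $e_i$. The residue at infinity vanishes by
the condition on $\epsilon$. Purity on regular surfaces gives
$\beta_\epsilon \in \Br(Y)$.

Let $z$ be an \'etale subscheme of $Y_{k_v}$ which $\pi$ maps isomorphically onto the
zero scheme of a monic polynomial $\phi \in k_v[t]$ prime to $\Delta$. Identifying
$\frac{1}{2}\ZZ/\ZZ$ with $\ZZ/2$, the projection formula gives
\[
\inv_v \beta_\epsilon(z) = \sum\nolimits_i \epsilon_i\, a_{i,v}(\phi),
\quad\text{where}\;
a_{i,v}(\phi) \coloneqq \sum\nolimits_{w \mid v} \inv_w(\chi_i,\phi(e_i)),
\]
and $w$ runs over the places of $k_i$ above $v$.

The following form of Dirichlet's theorem will be applied to each $k_i$.

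\begin{Lemma}\label{approx-dirichlet}
Let $E$ be a global function field, $\chi \in \mathrm{H}^1(E,\ZZ/2)$, and $S$, $S_0$
disjoint finite sets of places, with $S_0 \neq \varnothing$ and $\chi$ unramified
outside $S$. Let $\alpha_w \in E_w^\times$, for $w \in S$, satisfy
$\sum_{w \in S} \inv_w(\chi,\alpha_w) = 0$. Then there is $\alpha \in E^\times$,
arbitrarily close to the $\alpha_w$, which is integral outside $S \cup S_0$ and
vanishes there only at places where $\chi$ is trivial.
\end{Lemma}

\begin{proof}
If $\chi = 0$, this is strong approximation. Otherwise, let $L/E$ be the quadratic
extension defined by $\chi$. By class field theory, the id\`ele equal to $\alpha_w$
on $S$ and to $1$ elsewhere has the form $\alpha_0 \mathrm{N}(\xi)$, with
$\alpha_0 \in E^\times$ and $\xi$ an id\`ele of $L$. Take the quotient of the id\`ele
class group of $L$ by small open subgroups at the places above $S$, the full local
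groups above $S_0$, and the local units elsewhere. This is finite because
$S_0 \neq \varnothing$. The places of $L$ of relative degree $2$ have Dirichlet
density zero. So by Chebotarev's theorem, the class of $\xi^{-1}$ is that of a
uniformizer at a place $u$ which is split over $E$ and not above $S \cup S_0$. This
yields $\eta \in L^\times$ close to $\xi$ above $S$ such that $\eta/\xi$ has divisor
$u$ away from $S \cup S_0$. Take $\alpha \coloneqq \alpha_0\mathrm{N}(\eta)$.
\end{proof}

\begin{Theorem}\label{approx-main}
Let $X$ be a quartic del Pezzo surface over $k$. Then $X(k)$ is dense in
$X(\Ad_k)^{\Br}$.
\end{Theorem}

\begin{proof}
We may assume that $X(\Ad_k)^{\Br} \neq \varnothing$. By \parref{approx-existence}
and \parref{geometry-cubic}, a blowup $Y$ of $X$ at a rational point is as in
\parref{approx-classes}. The blowup is surjective on local points and induces an
isomorphism of Brauer groups. So it suffices to approximate
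$(y_v) \in Y(\Ad_k)^{\Br}$ at a given nonempty finite set of places $S$.

Let $\rho$ and $c$ be as in \parref{geometry-sym}. Enlarge $S$ so that, outside $S$,
all $\beta_\epsilon(y_v)$ and $\beta_\epsilon(c)$ vanish, $\Delta$ is integral with
unit discriminant, and the $\chi_i$ are unramified. Enlarge it further so that $\pi$
spreads out to a family of plane conics which is smooth away from $\Delta = 0$ and
consists there of pairs of distinct lines permuted according to the $\chi_i$.

\textbf{Step 1.} For $v \in S$, after moving $y_v$ slightly,
\parref{geometry-sym} provides a general point $z_v \in (\Sym^9 Y)(k_v)$ with
$\rho(z_v) = y_v$. We may take it to be as in \parref{approx-classes}, with monic
separable polynomial $\phi_v$ of degree $9$. As $\rho$ is continuous at $z_v$, it
suffices to approximate the $z_v$ by a $k$-point of $\Sym^9 Y$. Since
$[z_v] = [y_v] + c$ and $c$ is a global class, reciprocity gives
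$\sum_{v \in S} \inv_v \beta_\epsilon(z_v) = 0$ for all $\epsilon$ as in
\parref{approx-classes}. This means that the vector
$a \coloneqq (\sum_{v \in S} a_{i,v}(\phi_v))_i$ lies in the image of
\[
\theta \coloneqq (\Cor_{k_i/k}\chi_i)_i \colon \Gal(k^s/k) \to (\ZZ/2)^r.
\]

\textbf{Step 2.} As in Harari's formal lemma \cite{Har}, we correct $a$ at an
additional place. Choose $v_1 \notin S$ with large residue field whose Frobenius
maps to $a$ under $\theta$. Let $\phi_{v_1}$ be monic with nine distinct roots in
$k_{v_1}$, of which one has valuation $-1$ and the others are integral with $\Delta$
a unit at them. Then $\phi_{v_1}(e_i)$ has valuation $-1$ at each place above $v_1$,
so $(a_{i,v_1}(\phi_{v_1}))_i = a$. The fibres of $\pi$ over the nine roots have
smooth reduction and hence $k_{v_1}$-points, giving a cycle $z_{v_1}$. Adding $v_1$
to $S$, we may therefore assume that $a = 0$.

\textbf{Step 3.} Choose $v_0 \notin S$ which splits completely in the field of
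definition of the $27$ lines of $Y$. Since $a = 0$, \parref{approx-dirichlet}
provides $\alpha_i \in k_i^\times$ close to $\phi_v(e_i)$ for $v \in S$, which away
from $S \cup \{v_0\}$ is integral and vanishes only where $\chi_i$ is trivial. Let
$\phi_0 \in k[t]$ be the polynomial of degree at most $4$ with
$\phi_0(e_i) = \alpha_i$ for all $i$. It is integral outside $S \cup \{v_0\}$, and
close to the remainder of $\phi_v$ modulo $\Delta$ for $v \in S$. Strong
approximation away from $v_0$ gives a monic quartic $\psi \in k[t]$ such that
\[
\phi \coloneqq \phi_0 + \Delta\psi
\]
is integral outside $S \cup \{v_0\}$ and close to $\phi_v$ for $v \in S$. In
particular, $\phi$ is separable and prime to $\Delta$.

\textbf{Step 4.} Let $C$ be the fibre of $\pi$ over the \'etale algebra
$E \coloneqq k[t]/(\phi)$. We claim that this smooth conic has a point at every
place $w$ of $E$. Above $S$, the implicit function theorem provides points which
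together form a cycle close to $z_v$. Above $v_0$, the morphism $\pi$ has a section.
At any other $w$, the element $t \in E$ is integral, and by Hensel's lemma it
suffices to find a smooth rational point on the reduction of $C$. This is clear if
the reduction is smooth. Otherwise, $t$ reduces to a root of $\Delta$, and so
determines a place of some $k_i$ whose residue field embeds in that of $w$. The
element $\alpha_i = \phi(e_i)$ vanishes at this place, so $\chi_i$ is trivial there,
and both lines of the reduction are rational. This proves the claim.

The Hasse principle and weak approximation for conics now give a point of $C(E)$
close to the chosen points above $S$. It defines a $k$-point of $\Sym^9 Y$ close to
each $z_v$, as required.
\end{proof}

\section{Intersections of higher dimension}\label{section-higher}
In this section, we deduce Theorem \parref{intro-higher} by cutting down to a
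quartic del Pezzo surface with constant Brauer group. The same reduction is used
over number fields in \cite[Chapter 3]{Wit}. It rests on the following known
criterion, which we prove in a form independent of the characteristic.

\begin{Lemma}\label{higher-brauer}
Let $X$ be a quartic del Pezzo surface over $k$ such that the image $G$ of the Galois
group in the automorphism group of $P = \Pic(X_{k^s})$ has order divisible by $5$.
Then $\Br(k) \to \Br(X)$ is surjective.
\end{Lemma}

\begin{proof}
The surface $X_{k^s}$ is a blowup of the plane in five rational points, so its
Brauer group vanishes. It therefore suffices to show that $\mathrm{H}^1(G,P) = 0$.
As $P$ is unimodular, this group is dual to the torsion subgroup of $P_G$.

An element $\gamma \in G$ of order $5$ fixes one of the $16$ lines, say $\ell$.
Contracting the five lines $e_1,\ldots,e_5$ meeting $\ell$ gives a basis
$h,e_1,\ldots,e_5$ of $P$ in which $\gamma$ fixes $h$ and permutes the $e_i$
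cyclically. The coinvariants of $\gamma$ are thus free on the common image $e$ of the
$e_i$ and on $r \coloneqq h - 3e$. The lines $e_i$, $h - e_i - e_j$, and
$\ell = 2h - \sum e_i$ map to $e$, $e + r$, and $e + 2r$, respectively. Since the
lines generate $P$, the group $P_G$ is obtained by identifying the images of lines
in the same $G$-orbit. So $P_G$ has torsion only if $G$ preserves
$\{\ell,e_1,\ldots,e_5\}$ and moves $\ell$. This is impossible, because $\ell$ is the
only one of these six lines that meets all the others.
\end{proof}

\para{Hyperplane sections}\label{higher-sections}
Let $X \subset \PP^n$ be a smooth complete intersection of two quadrics over a field,
with $n \geq 5$. Every hyperplane section of $X$ has isolated singularities: along a
curve of singular points, the equation of the hyperplane would give a nonzero section
of the twisted conormal bundle $\sO_X(-1)^{\oplus 2}$. Being a complete intersection
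of dimension at least $2$, every hyperplane section is therefore geometrically
integral.

Over $k$, apply this to the smooth reductions of $X$. The Lang--Weil estimates and
Hensel's lemma then provide a finite set of places $S_X$ such that, for
$v \notin S_X$, every hyperplane section of $X_{k_v}$ has a $k_v$-point.

\begin{Lemma}\label{higher-monodromy}
Suppose that $n = 5$. For infinitely many places $v$, there is a nonempty
$v$-adically open set of hyperplanes such that, for each $k$-rational hyperplane $H$
in this set, $X \cap H$ is smooth and satisfies the hypothesis of
\parref{higher-brauer}.
\end{Lemma}

\begin{proof}
Let $(Q_t)_{t \in \PP^1}$ be the pencil of quadrics containing $X$. The pairs $(H,t)$
for which $Q_t \cap H$ is singular form a divisor $Z$ in
$(\PP^5)^\vee \times \PP^1$. It is cut out by the half-discriminant, which has degree
$5$ in $t$. When $X \cap H$ is smooth, this quintic has distinct roots: see
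\cite{Reid} in odd characteristic and \cite{DD} in characteristic $2$.

The singular locus of $Q_t$ is disjoint from $X$, so geometrically $Q_t$ is either
smooth or a cone with a point as vertex over a smooth quadric. The fibre of $Z$ over
$t$ is accordingly the dual variety of $Q_t$, or the set of hyperplanes through the
vertex. All fibres are thus irreducible of dimension at most $4$, and so $Z$ is
geometrically irreducible.

It follows that the generically \'etale cover $Z \to (\PP^5)^\vee$ has transitive
geometric monodromy group, which then contains a $5$-cycle. Consider the places $v$
which split completely in the constant field of its Galois closure. For almost all of
them, Chebotarev's theorem over the residue field provides a hyperplane modulo $v$
with smooth section and irreducible quintic. Let $H$ be a $k$-rational hyperplane with
this reduction. Then the Galois group of $k$ is transitive on the five singular
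quadrics containing $X \cap H$.

The plane of a conic on $X \cap H$ lies in a unique quadric of the pencil. This
quadric is singular, and so depends only on the class of the conic. Every singular
quadric arises in this way, since it contains a plane. Hence the Galois action on the
five quadrics factors through $G$, and $5$ divides the order of $G$.
\end{proof}

\begin{Theorem}\label{higher-main}
Let $X \subset \PP^n$, with $n \geq 5$, be a smooth complete intersection of two
quadrics over $k$. Then $X(k)$ is dense in $X(\Ad_k)$.
\end{Theorem}

\begin{proof}
Induct on $n$. Let $(x_v) \in X(\Ad_k)$ be given, to be approximated at a finite set
$S$ which we may take to contain $S_X$. For $v \in S$, choose a hyperplane $H_v$ over
$k_v$ through $x_v$ and transverse to $X$ there. By weak approximation and Bertini's
theorem, there is a $k$-rational hyperplane $H$ close to each $H_v$ with $X \cap H$
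smooth. When $n = 5$, we also require that $H$ lie in the open set of
\parref{higher-monodromy} at some place outside $S$.

The section $X \cap H$ has points close to $x_v$ for $v \in S$ by the implicit
function theorem, and has points at all other places by \parref{higher-sections}. If
$n > 5$, the result follows by induction. If $n = 5$, then $X \cap H$ is a quartic
del Pezzo surface all of whose adelic points are orthogonal to its Brauer group by
\parref{higher-brauer}, and the result follows from \parref{approx-main}.
\end{proof}

\end{document}
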